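\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[letterpaper,hmargin=1.0in,vmargin=1.0in]{geometry}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\Y}{\mathbb{Y}}
\newcommand{\ca}{\mathcal{A}}
\newcommand{\cc}{\mathcal{C}}
\newcommand{\ce}{\mathcal{E}}
\newcommand{\cf}{\mathcal{F}}
\newcommand{\cg}{\mathcal{G}}
\newcommand{\ck}{\mathcal{K}}
\newcommand{\cp}{\mathcal{P}}
\newcommand{\cs}{\mathcal{S}}
\newcommand{\ct}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\rank}{\operatorname{rank}}
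\newcommand{\dep}{\operatorname{depth}}

\begin{document}
\title{Lipschitz Bijections between Random Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Basu, Sidoravicius and Sly proved that a field of fair coin tosses on $\Z^2$ almost surely has an injective Lipschitz embedding into an independent copy. We show that the embedding can be taken to be a bijection of the lattice, in every dimension $d$, with a Lipschitz constant that does not depend on $d$. For $q$ equally likely colours we find the best constant up to an absolute factor, for all $q$ and $d$. Lipschitz bijections also exist between any two fields of finite energy on the same finite alphabet. For i.i.d.\ fields we show that the bijection can never be bi-Lipschitz, and that the alphabet cannot be infinite.
\end{abstract}

\section{Introduction}\label{s:intro}

Can one random configuration be found inside an independent one, if distances may be stretched only by a bounded factor? This question has been studied for sequences \cite{GLR,BS,Gacs} and for fields \cite{GH,BSS}. Here we ask for more, namely that the second configuration be a rearrangement of the first, with no site left over.

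Let $\X=\{X_v\}_{v\in\Z^d}$ and $\Y=\{Y_v\}_{v\in\Z^d}$ take values in a countable set of colours. An \textbf{$M$-embedding} of $\X$ into $\Y$ is an injection $\phi:\Z^d\to\Z^d$ such that
\[
X_v=Y_{\phi(v)}\quad\text{and}\quad \|\phi(u)-\phi(v)\|\le M\|u-v\|\qquad\text{for all }u,v\in\Z^d,
\]
where $\|\cdot\|$ is the Euclidean norm. Basu, Sidoravicius and Sly \cite{BSS} proved that for independent i.i.d.\ $\mathrm{Ber}(\frac12)$ fields on $\Z^2$ an $M$-embedding exists almost surely when $M$ is large. They note that their proof extends to $d>2$ with $M=M(d)$. Their embeddings use only a small proportion of the sites of $\Y$.

Let $\rho_d(q)$ be the smallest radius $r$ such that $\{v\in\Z^d:\|v\|\le r\}$ has at least $q$ points. Thus $\rho_d(q)=1$ for $2\le q\le 2d+1$, and $\rho_d(q)$ has order $q^{1/d}$ when $d$ is fixed.

\begin{maintheorem}\label{t:main}
There is an absolute constant $C$ such that the following holds for all $d\ge1$ and $q\ge2$. Let $\X$ and $\Y$ be independent fields on $\Z^d$ of i.i.d.\ variables, uniform on $q$ colours. Almost surely there is a \emph{bijective} $C\rho_d(q)$-embedding of $\X$ into $\Y$. Almost surely there is no $M$-embedding, bijective or not, with $M<\rho_d(q)$.
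\end{maintheorem}

In particular, one constant serves for coin tosses in all dimensions. The existence of a bijection does not need the fields to be i.i.d., stationary, or equally distributed. Say that a field with a finite set of at least two colours has \textbf{finite energy $\delta>0$} if every colour has conditional probability at least $\delta$ at every site, given the colours of all other sites.

\begin{maintheorem}\label{t:energy}
Let $\X$ and $\Y$ be independent fields on $\Z^d$ with the same finite set of colours, both of finite energy $\delta$. Almost surely there is a bijective $M$-embedding of $\X$ into $\Y$ with $M=C\rho_d(\delta^{-1}\log\delta^{-1})$, where $C$ is absolute. Almost surely there is also an embedding which is bi-Lipschitz onto its image.
\end{maintheorem}

This covers all Gibbs states of the Ising and Potts models at every positive temperature. It also shows that a $\mathrm{Ber}(0.99)$ field is a Lipschitz rearrangement of a $\mathrm{Ber}(0.01)$ field. It is natural to try to combine the two conclusions of Theorem~\ref{t:energy}, or to allow infinitely many colours. Both are impossible.

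\begin{maintheorem}\label{t:no}
Let $d\ge1$, and let $\X$ and $\Y$ be independent i.i.d.\ fields on $\Z^d$ with marginals $\mu$ and $\nu$.
\begin{enumerate}
\item[\rm i.] If $\mu$ is not a point mass, then almost surely no bi-Lipschitz bijection of $\Z^d$ is an embedding of $\X$ into $\Y$.
\item[\rm ii.] If $\mu=\nu$ has infinite support, then almost surely there is no $M$-embedding of $\X$ into $\Y$ for any $M$.
\end{enumerate}
\end{maintheorem}

So an i.i.d.\ field embeds into an independent copy if and only if it takes finitely many values, and then it does so bijectively. For finitely supported $\mu$ and $\nu$, a bijective embedding exists if and only if the supports agree. Indeed, if $\nu$ has an extra colour there is no embedding at all, because for $p<1$ there is almost surely no Lipschitz injection of $\Z^d$ into the open sites of site percolation on $\Z^d$ with parameter $p$ (\cite[Theorem 1(c)]{GH}; this is trivial for $d=1$). We do not determine the best value of $C$, and we do not classify pairs of different laws with infinite support.

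\subsection{Related Works}
The problem for sequences was posed by Grimmett, Liggett and Richthammer \cite{GLR}, and solved by Basu and Sly \cite{BS} and by G\'acs \cite{Gacs}. The method of \cite{BS}, carried to higher dimensions in \cite{BSS}, measures a difficult region by the probability that it fits a random partner. It proves power law tails for this probability on doubly exponential scales, giving up a little of the exponent at each scale and gaining from repeated trials. We take this scheme from those papers.

Our geometry instead comes from the Lipschitz percolation of Dirr, Dondl, Grimmett, Holroyd and Scheutzow \cite{DDGHS}, where the minimum of open surfaces is again open. In their model the sites are independent, which yields embeddings into a lattice of higher dimension \cite{GH}. In ours the sites are dependent along entire lines.

Bijections meet obstructions that injections do not. Separated nets need not be bi-Lipschitz equivalent to a lattice \cite{BK,McM}, and there are related obstructions to Lipschitz bijections \cite{DKK}. Benjamini and Shamov \cite{BeSh} showed that a bi-Lipschitz bijection of $\Z$ is at bounded distance from an isometry, from which the case $d=1$ of Theorem~\ref{t:no}(i) can also be deduced. For recent work comparing the geometry of two independent random sets, see \cite{BBTZ,LYZ}.

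\subsection{Outline of the proof}
We first match each site $v$ of $\X$ with a block of $\Y$ that contains the colour $X_v$. Sites are displaced only in the direction $e_1$, so a matching is described by a real Lipschitz function, which we call an open surface. Local pieces of surface are glued by taking their minimum, and no block boundaries have to be constructed. Pieces over typical cells exist with high probability. Pieces over bad regions exist with a probability whose negative moments we bound recursively, and the local lemma combines the two. The argument needs only $O(d^2q)$ sites in a block, and this is why $C$ is absolute.

To obtain a bijection we fold the lattice, so that each bounded region of $\Y$ is covered again by an extremely distant part of $\X$. Far enough away, $\X$ contains any finite pattern, and the surface can be steered to put that pattern where we want. We ask for the pattern formed by the unused sites of the region, and repeat in a back-and-forth manner. Up to rescaling and bounded errors, all our maps preserve the lines parallel to $e_1$. This keeps the counts of unused sites regular enough for them to be filled in a Lipschitz way.

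\subsubsection{Parameters}
We write $|\cdot|$ for the maximum norm, $\#$ for cardinality, and $B(A,r)$ for the set of lattice points within distance $r$ of a point or set $A$ in $\R^d$. From now on distances and Lipschitz constants refer to $|\cdot|$ unless we say otherwise. Set
\[
\begin{gathered}
m=10^5d,\qquad m_k=m(1+2^{-k}),\qquad L_0=2^{C_0d},\qquad L_{k+1}=L_k^8,\\
H_k=L_k^{1/2},\qquad \eps_k=L_k^{-100d},\qquad \eta=\eps_0^{10}.
\end{gathered}
\]
Here $C_0$ is a large absolute integer. All numerical inequalities below hold for every $d$ and $k$ once $C_0$ is large enough. Note that $\log(1/\eta)=O(d^2)$.

\subsection*{Organization of the paper}
Section~\ref{s:structure} states a general theorem on open surfaces and sets up the multi-scale structure. Section~\ref{s:rec} states the recursive estimates and derives that theorem from them. Section~\ref{s:geo} constructs the maps of Theorems~\ref{t:main} and~\ref{t:energy}. The induction is completed in Sections~\ref{s:good} and~\ref{s:tail}. Section~\ref{s:no} proves the negative statements.

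\section{The Multi-scale Structure}\label{s:structure}

\subsection{Open Surfaces}
Let $\xi^1$ and $\xi^2$ be independent i.i.d.\ fields on $\Z^d$, each taking finitely many values, and let $\sim$ be a relation between their values. We call $i\in\{1,2\}$ a \textbf{side}, always write $j=3-i$, and put
\[
\P_i=\P(\,\cdot\mid\xi^i),\qquad p_i=\P_i(\xi^1_0\sim\xi^2_0).
\]
A \textbf{surface} is a $\frac12$-Lipschitz function $h:\Z^d\to\R$. It defines the map
\[
f_h(v)=v+\bigl(v_1+\lfloor h(v)\rfloor\bigr)e_1 .
\]
Since $|f_h(u)-f_h(v)|\ge|u-v|$, this map is injective. The surface is \textbf{open at $v$} if $\xi^1_v\sim\xi^2_{f_h(v)}$. Replacing $h$ by the surface $\lfloor 2h\rfloor/2$ does not change $f_h$, so questions of measurability reduce to discrete ones, and we do not mention them again.

\begin{theorem}\label{t:surface}
Suppose that
\begin{equation}\label{e:hyp}
\E\, p_i^{-4m}\le1+\eta\qquad(i=1,2).
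\end{equation}
For each $\frac1{10}$-Lipschitz $g:\Z^d\to\R$ there is almost surely a surface $h\ge g$, open at every site, with $h(v)-g(v)=o(|v|)$.
\end{theorem}

We assume \eqref{e:hyp} in Sections~\ref{s:structure}, \ref{s:rec}, \ref{s:good} and~\ref{s:tail}.

\subsection{Cells, Plates and Cups}
Let $\Lambda_k=L_k\Z^d$. The \textbf{cell} of $z\in\Lambda_k$ is $z+\{0,\dots,L_k-1\}^d$. A \textbf{$k$-profile} is a deterministic $\sigma_k$-Lipschitz function $g:\Z^d\to\R$, where
\[
\sigma_k=\frac14-\sum_{l=1}^k\frac{3H_l}{L_l}\ge\frac18 .
\]
The positions in the two fields that a profile associates with $v$ are $\pi^g_1(v)=v$ and $\pi^g_2(v)=v+(v_1+g(v))e_1$. For both sides,
\begin{equation}\label{e:pi}
|u-v|\le|\pi^g_i(u)-\pi^g_i(v)|\le\tfrac52|u-v| .
\end{equation}
In the next definitions $g$ is a $k$-profile, $L=L_k$ and $H=H_k$.

\begin{definition}[Plates and Cups]
For finite $W\subset\Z^d$, the \textbf{plate} event $\cp_k(g,W)$ is that some surface $h$ with $|h-g|\le H$ is open on $W$. For $z\in\Lambda_k$, the \textbf{cup} event $\cc_k(g,z)$ is that there is a surface $h\ge g-7H$ such that
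\begin{enumerate}
\item[\rm i.] $h\le g-H$ on the cell of $z$, and $h>g+H$ outside $B(z,3L)$;
\item[\rm ii.] $h$ is open at every $v$ with $h(v)\le g(v)+H$.
\end{enumerate}
\end{definition}

The plate event depends on each $\xi^i$ only in $B(\pi_i^g(W),L)$, and the cup event only in $B(\pi^g_i(z),8L)$.

\begin{lemma}[Gluing]\label{l:glue}
Let $W,W_1,\dots,W_n$ be finite sets, with the $W_l$ at mutual distances at least $L$. Suppose that every $\cp_k(g,W_l)$ holds, and that every site of $W\setminus\bigcup_l W_l$ lies in a cell whose cup event holds. Then some surface $h$ with $|h-g|\le7H$ is open on $W$.
\end{lemma}

\begin{proof}
The function which agrees on each $W_l$ with the surface of its plate is $\frac12$-Lipschitz, since $L\ge8H$. Extend it to $\Z^d$ with the same Lipschitz constant and truncate at $g\pm H$, to get a surface $h_0$. (If $n=0$ take $h_0=g$.) Let $h$ be the minimum of $h_0$ and of one surface $h_z$ for each cell meeting $W$ whose cup event holds. Let $v\in W$. If $h(v)=h_z(v)$ for some $z$, then $h_z(v)\le h_0(v)\le g(v)+H$, so $h$ is open at $v$. Otherwise $h_z(v)>h_0(v)\ge g(v)-H$ for all these $z$. Then $v$ is in none of their cells, so it lies in some $W_l$, where $h_0$ is open.
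\end{proof}

\subsection{Skeletons and their Weights}
Fix a $k$-profile $g$ and a side $i$. Suppose that each $z\in\Lambda_k$ has been declared good or bad, as a function of $\xi^i$.

A \textbf{skeleton} is a finite non-empty set $S\subset\Lambda_k$ whose points are at mutual distances greater than $60L$, and which is connected when points at distance at most $1000L$ are joined. At most $2001^{2ds}\le2^{ms}$ skeletons of size $s$ contain a given point. The \textbf{rim} of $S$ is the set of $z\in\Lambda_k$ with $60L<\dist(z,S)\le170L$. The skeleton is \textbf{active} if all its points are bad and all points of its rim are good. Its \textbf{core} is $\ck(S)=B(\pi^g_j(S),160L)$, which we regard as a set of sites of the other field $\xi^j$. Put
\begin{align*}
\ca(S,z)&=\bigl\{\P\bigl(\cc_k(g,z)^c\bigm|\xi^i,\ \xi^j|_{\ck(S)}\bigr)>\eps_k\bigr\},\\
\cf(S)&=\cp_k\bigl(g,B(S,61L)\bigr)\setminus\bigcup_{z\text{ in the rim of }S}\ca(S,z).
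\end{align*}
Given $\xi^i$, the event $\cf(S)$ is determined by $\xi^j$ on the core. It says that the core is a suitable partner for the bad region, and does not spoil the cups around it. The \textbf{weight} of $S$ is
\[
w(S)=1/\P_i(\cf(S))\ \text{ if $S$ is active},\qquad w(S)=0\ \text{ otherwise}.
\]

\subsection{Good Cells}
\begin{definition}[Good and Bad Points]\label{d:bad}
Let $g$ be a $k$-profile and $i$ a side. A point $z\in\Lambda_k$ is \textbf{bad} if
\begin{enumerate}
\item[\rm (B1)] $\P_i(\cc_k(g,z)^c)>\eps_k^3$.
\end{enumerate}
When $k=0$ it is also bad if $\P_i(g\text{ is open on }B(z,9L_0))<\frac12$. When $k\ge1$ it is also bad if, for some $t\in\{L_{k-1}^2,2L_{k-1}^2,\dots,L_{k-1}^3\}$, one of the following holds at level $k-1$ for the profile $g+t$ and the side $i$:
\begin{enumerate}
\item[\rm (B2)] $B(z,10L_k)$ contains $40$ bad points at mutual distances greater than $60L_{k-1}$;
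\item[\rm (B3)] $B(z,10L_k)$ contains a skeleton of weight greater than $L_{k-1}$.
\end{enumerate}
All other points are \textbf{good}.
\end{definition}

\begin{observation}[Locality]\label{o:local}
Whether $z\in\Lambda_k$ is bad is determined by $\xi^i$ on $B(\pi^g_i(z),30L_k)$. The weight of a level $k$ skeleton $S$ is determined by $\xi^i$ on $B(\pi^g_i(S),455L_k)$.
\end{observation}

Indeed, by \eqref{e:pi} the first claim holds for $k=0$, and at each level it implies the second. The second at level $k-1$ implies the first at level $k$, since $25L_k+L_{k-1}^3+455L_{k-1}\le30L_k$. In particular, the points of a skeleton are bad independently, and skeletons at mutual distances greater than $1000L_k$ have independent weights.

\section{Recursive Estimates}\label{s:rec}
We prove three estimates together by induction on $k$. Each is asserted for every $k$-profile $g$, both sides $i$, and every $z\in\Lambda_k$.
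\begin{itemize}
\item \textbf{Good Cell Estimate:}
\begin{equation}\label{e:good}
\P(z\text{ is bad})\le\eps_k .
\end{equation}
\item \textbf{Tail Estimate:} summing over the skeletons that contain $z$,
\begin{equation}\label{e:tail}
\sum_{S\ni z}\E\,w(S)^{m_k}\le\eps_k .
\end{equation}
\item \textbf{Plate Estimate:} whenever $\#W\le L_k^{2d}$,
\begin{equation}\label{e:plate}
\E\bigl[\P_i(\cp_k(g,W))^{-m}\bigr]\le L_k .
\end{equation}
\end{itemize}
By (B1), the estimate \eqref{e:good} implies
\begin{equation}\label{e:cup}
\P(\cc_k(g,z)^c)\le2\eps_k .
\end{equation}

\begin{theorem}[Recursive Theorem]\label{t:rec}
If \eqref{e:good}, \eqref{e:tail} and \eqref{e:plate} hold at level $k$, then they hold at level $k+1$.
\end{theorem}

This is proved in Sections~\ref{s:good} and~\ref{s:tail}. We shall use the Lov\'asz local lemma \cite[Lemma 5.1.1]{AS} in the following form. If each of $n$ events has probability at most $p$ and is independent of the family of all but at most $D\ge1$ of the others, and $4pD\le1$, then with probability at least $(1-2p)^n$ none occurs. In particular,
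\begin{equation}\label{e:lll}
p=\eps_k,\quad D=L_k^{9d},\quad n\le sL_k^{9d}\qquad\Longrightarrow\qquad\P(\text{none occurs})\ge2^{-s}.
\end{equation}

\begin{theorem}\label{t:base}
The three estimates hold at level $0$.
\end{theorem}

\begin{proof}
Write $L,H,\eps$ for $L_0,H_0,\eps_0$. For a fixed surface $h$, injectivity of $f_h$ shows that $\P_i(h\text{ is open on }W)$ is a product of $\#W$ independent copies of $p_i$. Taking $h=g$ gives \eqref{e:plate}.

By \eqref{e:hyp}, a fixed surface fails to be open at a given site with probability at most $\eta$. The cup event holds if the surface $g(v)+3H(|v-z|/L-2)$ is open on $B(z,3L)$. So Markov's inequality gives
\[
\P(z\text{ is bad})\le(7L)^d\eta\eps^{-3}+2(19L)^d\eta\le\eps^4 .
\]

Let $S$ be an active skeleton of size $s$, and let $1/\Pi=\P_i(g\text{ is open on }B(S,61L))$. Condition on $\xi^i$ and on this openness. The variables $\xi^j_v$ remain independent. For $z$ in the rim, $\ca(S,z)$ depends on $\xi^j$ only in $B(\pi_j^g(z),8L)$. Its $\P_i$-probability is at most $\eps^2$, by Markov's inequality and the failure of (B1). Only the openness at sites of $B(z,9L)$ affects it, and $z$ is good, so its conditional probability is at most $2\eps^2\le\eps$. By \eqref{e:lll}, $w(S)\le2^s\Pi$. Also $\E\,\Pi^{4m}\le(1+\eta)^{s(123L)^d}\le4^s$, and $S$ is active with probability at most $\eps^{4s}$. By Cauchy--Schwarz, the sum in \eqref{e:tail} is at most $\sum_{s\ge1}(2^{3m+1}\eps^2)^s\le\eps$.
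\end{proof}

\subsection{Proof of the Surface Theorem}
\begin{proof}[Proof of Theorem~\ref{t:surface}]
By Theorems~\ref{t:rec} and~\ref{t:base}, \eqref{e:cup} holds at all levels. Apply it to the $k$-profile $g(v)+8H_k+|v|/L_k$ and to the cells meeting $B(0,L_{k+1})$, of which there are at most $L_k^{9d}$. By the Borel--Cantelli lemma and Lemma~\ref{l:glue}, almost surely there is $k_0$ such that for each $k\ge k_0$ some surface $h_k$ is open on $B(0,L_{k+1})$ and satisfies
\[
H_k+|v|/L_k\le h_k(v)-g(v)\le15H_k+|v|/L_k\qquad(v\in\Z^d).
\]
Let $h=\min_{k\ge k_0}h_k$. The minimum is attained because $H_k\to\infty$, and $0\le h(v)-g(v)=o(|v|)$. If $|v|>L_{k+1}$ then $h_k(v)>h_{k+1}(v)$. So the minimum at $v$ is attained by a surface that is open at $v$.
\end{proof}

\section{Geometric Constructions}\label{s:geo}
Here we prove the existence statements of Theorems~\ref{t:main} and~\ref{t:energy}. Let $A$ be the set of colours and $q=\#A$. Put $\bar q=q$ in the first theorem and $\bar q=\delta^{-1}\log\delta^{-1}$ in the second. All constants implied by $O(\cdot)$ in this section are absolute.

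\subsection{Blocks and Lists}
We let $\xi^1$ take values in $A\cup\{*\}$, and let the values of $\xi^2$ be subsets of $A\cup\{*\}$, called \textbf{lists}. The relation $\sim$ is membership.

\begin{lemma}\label{l:lists}
There are $n_0=O(d^2\bar q)$ and a law for $(\xi^1,\xi^2)$ satisfying \eqref{e:hyp}, under which $\xi^1_0$ takes every colour with positive probability and every list contains a colour, such that the following holds. Given deterministic disjoint blocks $I_p\subset\Z^d$, $p\in\Z^d$, of size $n_0$, we can couple $(\xi^1,\xi^2)$ with $(\X,\Y)$ so that $\xi^1_v\in\{X_v,*\}$, and so that $\Y$ takes the colour $X_v$ somewhere in $I_p$ whenever $\xi^1_v\sim\xi^2_p$.
\end{lemma}

\begin{proof}
We use the inequality $x^{-4m}\le1+2^{4m+1}(1-x)$ for $\frac12\le x\le1$.

For Theorem~\ref{t:main}, let $n_0=\lambda q$ with an integer $\lambda\ge4m$. Let $\xi^1=\X$, and let $\xi^2_p$ be the set of colours of $\Y$ in $I_p$. Then $\E(1-p_i)\le e^{-\lambda}$, the variable $p_1$ is constant, and
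\[
\E\bigl[p_2^{-4m};\,p_2<\tfrac12\bigr]\le\sum_{1\le r<q/2}\binom qr\Bigl(\frac rq\Bigr)^{\lambda q-4m}\le2^{4m+1-\lambda}.
\]
So some $\lambda=O(d^2)$ gives \eqref{e:hyp}.

For Theorem~\ref{t:energy}, reveal $\X$ one site at a time. If $X_v=a$ and this had conditional probability $x\ge\delta$, set $\xi^1_v=a$ with probability $\delta/x$, and $\xi^1_v=*$ otherwise. Then $\xi^1$ is i.i.d.\ and each colour has probability $\delta$. Reveal $\Y$ one block at a time. Given the earlier blocks, $I_p$ misses a colour with probability at most $\beta=q(1-\delta)^{n_0}$. In that case let $\xi^2_p=\{a\}$, where $a$ is the colour of the first site of $I_p$. Otherwise choose $\xi^2_p$ at random, either as a single colour or as $A\cup\{*\}$, in such a way that each list $\{a\}$ has total probability exactly $\beta$ given the past. This is possible when $q\beta\le1$, and it makes $\xi^2$ i.i.d. Now $p_1\ge1-q\beta$ and $\E\,p_2^{-4m}\le1+q\beta\delta^{-4m}$, while $q\beta\le\delta^{-2}e^{-\delta n_0}$. So some $n_0=O(d^2\bar q)$ gives \eqref{e:hyp}.
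\end{proof}

The map $(v,e)\mapsto3v+e$ is injective on $\Z^d\times\{0,\pm e_1,\dots,\pm e_d\}$. So multiplying a radius $r\ge1$ by $4$ multiplies the number of lattice points in the Euclidean ball by at least $2d+1$. Hence a ball of radius $O(\rho_d(\bar q))$ has at least $900n_0$ points. Apply in each coordinate the injection sending $x\ge0$ to $2x$ and $x<0$ to $-2x-1$. It follows that we can fix an integer $K\ge1000$ with $K=O(\rho_d(\bar q))$ such that
\[
J=\{u\in\{0,\dots,K-1\}^d:\|u\|<K\}\quad\text{has at least $900n_0$ points.}
\]

This already gives the bi-Lipschitz embedding of Theorem~\ref{t:energy}. Take $I_p\subset4Kp+J$ and a surface $h$ that is open everywhere, and let $\phi(v)$ be a site of $I_{f_h(v)}$ with colour $X_v$. Since $\|u-v\|/\sqrt2\le\|f_h(u)-f_h(v)\|\le3\|u-v\|$, the ratio $\|\phi(u)-\phi(v)\|/\|u-v\|$ lies between $K/2$ and $14K$.

\subsection{Planting a Pattern}
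\begin{lemma}\label{l:plant}
Fix $b\ge1$. Almost surely the following holds for all large $T$. For every pattern $P:B(0,b)\to A$ there are an integer $0\le\tau\le T$ and a surface $h$ such that
\begin{enumerate}
\item[\rm i.] $h(u-\tau e_1)=2\tau$ and $\xi^1_{u-\tau e_1}=P(u)$ for all $u\in B(0,b)$;
\item[\rm ii.] $h$ is open outside $B(-\tau e_1,b)$, and $h(v)\le T-|v|/20$ for all $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
There are finitely many patterns, so fix one. Let $\ce$ be the event that such a surface exists with $\tau=0$ and some $T$. Theorem~\ref{t:surface} gives an open surface of the form $-|v|/10+o(|v|)$. Truncate it at $\pm\frac12(|v|-b)_+$. The new surface vanishes on $B(0,b)$ and differs from the old one at finitely many sites. Every list contains a colour, so assigning suitable colours to $\xi^1$ at finitely many sites makes $\ce$ occur. There are countably many such assignments, each of positive probability. Hence $\P(\ce\mid\xi^2)>0$ almost surely.

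By ergodicity of $\xi^1$ under the shift by $e_1$, almost surely there is $\tau\ge0$ for which the pair $(\xi^1_{\,\cdot-\tau e_1},\xi^2)$ satisfies $\ce$, with a surface $h'$ say. Put $h(v)=h'(v+\tau e_1)+2\tau$. Then $f_h(v)=f_{h'}(v+\tau e_1)$, so $h$ has the required properties for large $T$.
\end{proof}

\subsection{Folding the Lattice}
Let $N=K^d$. Write points as $(u,x)\in\Z\times\Z^{d-1}$, and put $\varrho(u,x)=|u|+|x|$, with $|x|=0$ if $d=1$. Starting from $s_0=1$ and $s_1=2$, define for $n\ge1$
\[
r_n=s_{n-1}-1,\qquad b_n=\lceil e^Ns_n\rceil+1,\qquad s_{n+1}=2a_n+2 .
\]
Here $a_n\ge100b_n$ is a deterministic multiple of $1000$, which will be chosen in \S\ref{s:finish} once $b_n$ is known. Let
\[
\Omega_n=\{y:\varrho(y)\le b_n\},\qquad T_n^\pm=\{y:\pm y_1\ge0,\ r_n\le\varrho(y)\le b_n\},
\]
\[
\Delta_n(u,x)=\max\{0,\ -u,\ r_n-u-|x|,\ u+|x|-b_n\}.
\]
The points $(\pm(a_n+u),x)$ with $20\Delta_n(u,x)<a_n$ form the two \textbf{fingers} of stage $n$. On them $|u|\le0.06a_n$ and $|x|\le0.11a_n$, so all fingers are disjoint. Define $F:\Z^d\to\Z^d$ by
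\[
F\bigl(\pm(a_n+u),x\bigr)=\bigl(\pm(u+20\Delta_n(u,x)),x\bigr)
\]
on the fingers, and as the identity elsewhere.

\begin{lemma}\label{l:fold}
The map $F$ is $O(1)$-Lipschitz and at most $9$-to-one. It satisfies $F(y\pm a_ne_1)=y$ for $y\in T_n^\pm$, and
\begin{equation}\label{e:causal}
F^{-1}(\Omega_n)\subset\Omega_n\cup\bigcup_{l\ge n}\bigl((\Omega_n+a_le_1)\cup(\Omega_n-a_le_1)\bigr).
\end{equation}
\end{lemma}

\begin{proof}
The map $F$ differs from the identity by the terms $\mp(a_n-20\Delta_n)_+e_1$, which are $40$-Lipschitz and have disjoint supports. The function $\Delta_n$ vanishes on $T_n^+$. At a point $w=(\pm(a_n+u),x)$ of a finger,
\[
\max\{r_n,\varrho(u,x)\}\le\varrho(F(w))\le\varrho(w)\le2a_n<r_{n+2}.
\]
So a point has preimages in the fingers of at most two stages. For fixed $x$, the function $u+20\Delta_n(u,x)$ is convex with increments in $\{-19,1,21\}$, so it takes each value at most twice. This gives at most $8+1$ preimages. The same display gives \eqref{e:causal}, because the fingers of stages $l<n$ lie in $\Omega_n$.
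\end{proof}

The \textbf{bin} of $p=(p_1,x)$ is the point $(\lfloor p_1/100\rfloor,x)$, and a bin $w$ \textbf{lies over} $F(w)$. At most $900$ points $p$ have their bins over a given $y$. For these $p$ we choose disjoint blocks $I_p\subset Ky+J$ of size $n_0$, and we use the coupling of Lemma~\ref{l:lists} for these blocks.

\subsection{Filling the Cubes}\label{s:fill}
Let $h$ be any surface. Ignoring colours for now, we turn it into a bijection that assigns $N$ sites to each cube $Ky+\{0,\dots,K-1\}^d$.

The \textbf{run} of a bin $w=(w_1,x)$ is the set of $v$ such that $f_h(v)$ has bin $w$. Along a line parallel to $e_1$ the first coordinate of $f_h$ increases in steps of $1$, $2$ or $3$. So the run has the form $\{(v_1,x):c(w)\le v_1<c(w+e_1)\}$ and has between $33$ and $100$ sites. We call the integers $c(w)$ \textbf{cuts}. Let $\Psi(v)$ be the image under $F$ of the bin of $f_h(v)$, and let $\ell(y)=\#\Psi^{-1}(y)\le900$. The cumulative deficit $G$ is defined by
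\[
G(0,x)=0,\qquad G(y+e_1)-G(y)=N-\ell(y),
\]
so that $|G(y)|\le N|y_1|$.

Call a function of $(u,x)$ \textbf{regular} if it is $O(1)$-Lipschitz in $x$ for each fixed $u$. The function $c$ is regular. So is $G$. Indeed, $G(y_1,x)-Ny_1$ counts, up to sign, the $v_1$ for which the first coordinate of $\Psi(v_1,x)$ lies between $0$ and $y_1$. As $\Psi$ is $O(1)$-Lipschitz, replacing $x$ by $x'$ affects only those $v_1$ for which this coordinate is within $O(|x-x'|)$ of $0$ or $y_1$. There are $O(|x-x'|)$ of them.

We share the deficit among the fingers by a slowly varying partition of unity. Let $\theta_0=0$, and for $n\ge1$ let
\[
\theta_n(y)=\min\Bigl\{1,\Bigl(1-\frac1N\log\frac{\varrho(y)}{s_n}\Bigr)_+\Bigr\},\qquad\theta_n(0)=1 .
\]
Then $\theta_n$ increases to $1$ with $n$, and
\begin{equation}\label{e:slow}
|\theta_n(y)-\theta_n(y')|\le\frac{|\varrho(y)-\varrho(y')|}{N\min\{\varrho(y),\varrho(y')\}} .
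\end{equation}
Define
\[
D_n^\pm(y)=\bigl(\lfloor\theta_n(y)G(y)\rfloor-\lfloor\theta_{n-1}(y)G(y)\rfloor\bigr)\mathbf 1_{\{\pm y_1>0\}},\qquad E_n^\pm(y)=D_n^\pm(y+e_1)-D_n^\pm(y).
\]

\begin{lemma}\label{l:deficit}
We have $\sum_{n,\pm}D_n^\pm=G$. If $D_n^\pm(y)\ne0$, then $y$ and $y-e_1$ both lie in $T_n^\pm$. The functions $D_n^\pm$ are regular, and $E_n^\pm\ge-4$.
\end{lemma}

\begin{proof}
The sum telescopes. If $\theta_n(y)\ne\theta_{n-1}(y)$, then $\varrho(y)<e^Ns_n$, and $\varrho(y)>s_{n-1}$ when $n\ge2$. This gives the second claim. Regularity follows from that of $G$, from \eqref{e:slow}, and from $|G(y)|\le N|y_1|$. For the last claim let $\chi=\theta_n-\theta_{n-1}\ge0$. Of the points $y$ and $y+e_1$, let $y'$ have the smaller value of $\varrho$ and let $y''$ be the other. Then
\[
(\chi G)(y+e_1)-(\chi G)(y)=\chi(y'')\bigl(N-\ell(y)\bigr)+G(y')\bigl(\chi(y+e_1)-\chi(y)\bigr)\ge-2
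\]
by \eqref{e:slow}. Rounding costs at most $2$ more. The indicator causes no jump, since $G=0$ where $y_1=0$.
\end{proof}

Now move the cut $c(y\pm a_ne_1)$ by $D_n^\pm(y)$, for all $n$, $\pm$ and $y$. The new cuts are regular, because $w_1$ determines the only pair $(n,\pm)$ that can move $c(w)$. They define \textbf{new runs}. A run changes only if its bin is $y\pm a_ne_1$ with $y\in T_n^\pm$, and then its length changes by $E_n^\pm(y)$. So the new runs are non-empty and partition $\Z^d$. By Lemmas~\ref{l:fold} and~\ref{l:deficit}, the new runs of the bins over $y$ contain
\[
\ell(y)+\sum_{n,\pm}E_n^\pm(y)=N
\]
sites in total. Write $y(v)=y$ for these sites.

Let $\dep(v)$ be the distance from $v_1+\frac12$ to the nearest new cut on the line of $v$. Order the $N$ sites with $y(v)=y$ by increasing depth, breaking ties by the bin and then by the position in the run. Let $\rank(v)\in\{1,\dots,N\}$ be the place of $v$ in this order. Fix a nearest neighbour path $\gamma(1)=0,\gamma(2),\dots,\gamma(N)$ through all of $\{0,\dots,K-1\}^d$, and put
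\[
\phi_0(v)=Ky(v)+\gamma(\rank(v)).
\]

\begin{proposition}\label{p:bij}
The map $\phi_0$ is a bijection of $\Z^d$, and $\|\phi_0(v)-\phi_0(v')\|\le O(K)\|v-v'\|$.
\end{proposition}

\begin{proof}
Bijectivity is clear. Let $t=|v-v'|\ge1$. The new cuts are regular and strictly increasing along lines. So the depths of $v$ and $v'$ differ by $O(t)$, and so do the bins of their new runs. The points $y(v)$ and $v$ agree in all coordinates but the first, so Lemma~\ref{l:fold} gives $\|y(v)-y(v')\|=O(\|v-v'\|)$. It remains to show that the ranks differ by $O(t)$.

At most $9$ bins lie over $y=y(v)$, and a run of length $l$ has $\min\{l,2r\}+O(1)$ sites of depth at most $r$. Hence
\begin{equation}\label{e:rank}
\rank(v)=\sum_{n,\pm}\min\{E_n^\pm(y),2\dep(v)\}+O(1),
\end{equation}
and the sum has $O(1)$ non-zero terms. Let $C_1$ be a large absolute constant. If $\dep(v)\le C_1t$, both ranks are $O(t)$. Otherwise the bins of the new runs of $v$ and $v'$ have the same first coordinate, and both runs are longer than $100$. So both have been changed, by the same pair $(n,\pm)$. Then $y(v)$ and $y(v')$ have the same first coordinate, and \eqref{e:rank} and the regularity of the functions $E_n^\pm$ finish the proof.
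\end{proof}

\subsection{Proof of the Main Theorems}\label{s:finish}
\begin{proof}[Construction of the bijections in Theorems~\ref{t:main} and~\ref{t:energy}]
Fix $\kappa>0$. We find a bijective $O(K)$-embedding with probability at least $1-\kappa$. This suffices, since the constant does not depend on $\kappa$.

\textbf{Choice of $a_n$.} The law of $(\xi^1,\xi^2)$ does not depend on the blocks, so we may use it to choose $a_n$. Let $h^0\ge0$ be an open surface with $h^0(v)=o(|v|)$, given by Theorem~\ref{t:surface}. Put $b=50(b_n+1)$ and $T=a_n/1000$. Choose $a_n$ so large that, with probability at least $1-\kappa2^{-n}$, we have $h^0<2T$ on $B(0,60a_n)$, and the conclusion of Lemma~\ref{l:plant} holds with this $T$ for both of the translated pairs
\[
\bigl(\xi^1_{\,\cdot+(\pm50a_n-T)e_1},\ \xi^2_{\,\cdot\pm100a_ne_1}\bigr).
\]
We work on the event that this holds for all $n$. Translate the surfaces of Lemma~\ref{l:plant} back and raise them by $2T$. For each sign and \emph{every} pattern $P$ we get a surface $h_n^\pm$ and a centre $o_n^\pm$ on the first axis such that
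\begin{equation}\label{e:flat}
f_{h_n^\pm}\bigl(o_n^\pm+(u,x)\bigr)=(\pm100a_n+2u,x),\qquad\xi^1_{o_n^\pm+(u,x)}=P(u,x)\qquad\text{for }(u,x)\in B(0,b).
\end{equation}
The surface $h_n^\pm$ exceeds $h^0$ on the box $B(o_n^\pm,b)$ and is open outside this box. It is at most $3T$ everywhere, and is negative outside $B(\pm50a_ne_1,a_n)$. These last balls are pairwise disjoint.

We shall choose the patterns in the order $n=1,2,\dots$, and let $h$ be the maximum of $h^0$ and all the $h_n^\pm$. Whatever the choices, $h$ is a surface, it is open outside the boxes, and it equals $h_n^\pm$ on the box of $h_n^\pm$. By \eqref{e:flat}, the bins in $\Omega_n\pm a_ne_1$ have runs of length $50$, which lie in that box. The surfaces $h_l^\pm$ with $l\ge n$ affect only sites whose bins satisfy $|w_1|\ge0.9a_l>b_n$, both with and without them. So they do not affect the runs of the bins in $\Omega_n$, or the values of $f_h$ on those runs.

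\textbf{The map.} Call a bin \textbf{special of stage $n$} if it belongs to $\Omega_n\pm a_ne_1$ and lies over a point of $\Omega_n$. Call all other bins, and the sites of their runs, \textbf{ordinary}. In \S\ref{s:fill} we moved only cuts between two special bins, so ordinary runs are unchanged. An ordinary site has depth less than $50$ and hence rank at most $900$. So $\phi_0(v)\in Ky(v)+J$ for such a site, and this set also contains $I_{f_h(v)}$.

We shall ensure that $h$ is open at every ordinary site $v$. Then $I_{f_h(v)}$ has a first site of colour $X_v$, and these sites are distinct for distinct $v$. For each $y$, choose by a fixed rule a permutation of $Ky+J$ which takes $\phi_0(v)$ to that site, for every ordinary $v$ with $y(v)=y$. Let $\phi$ be $\phi_0$ followed by these permutations. They move points by Euclidean distance at most $2K$. By Proposition~\ref{p:bij}, $\phi$ is a bijection with Euclidean Lipschitz constant $O(K)$, and it preserves the colour of every ordinary site.

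\textbf{Choice of the patterns.} Suppose the surfaces of stages less than $n$ have been chosen, and let $y\in\Omega_n$. By \eqref{e:causal}, a bin over $y$ either lies in $\Omega_n$, and then its run is already determined, or is special of a stage $l\ge n$, and then its run has length $50$. So $\ell$ is determined on $\Omega_n$. Therefore so are $G(y)$, $G(y+e_1)$, and the lengths of all new runs over $y$. The ordinary sites over $y$ and their blocks are determined too. Thus for every bin over $y$ and every $r$, we already know the image under $\phi$ of the $r$th site of its new run.

This applies to all special bins of stage $n$. The new run of such a bin $y'\pm a_ne_1$, where $y'=(y_1',x)\in\Omega_n$, begins at $o_n^\pm+(50y_1'+D_n^\pm(y'),x)$. So its position relative to $o_n^\pm$ is known as well. We may therefore define the pattern for $h_n^\pm$ as follows. If the bin of $p=(\pm100a_n+2u,x)$ is special, let $P(u,x)$ be the colour of $\Y$ at $\phi(o_n^\pm+(u,x))$. Otherwise let $P(u,x)$ be a colour in the list $\xi^2_p$.

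By \eqref{e:flat}, $h$ is then open at the ordinary sites of the box, and $X_v=Y_{\phi(v)}$ at its other sites. Every site that is not ordinary lies in one of the boxes, so $\phi$ preserves all colours.
\end{proof}

\section{Estimates for Good Cells}\label{s:good}
In this section and the next we prove Theorem~\ref{t:rec}, so we assume the estimates at level $k$. Write $L,H,\eps$ for $L_k,H_k,\eps_k$, and $L'=L^8$, $H'=L^4$, $\eps'=\eps^8$ for the values at level $k+1$. The set of \textbf{trials} is $\ct=\{L^2,2L^2,\dots,L^3\}$. It has $L$ elements, and $t+7H\le H'$ for all $t\in\ct$.

\subsection{Crossing a Finite Set}
Fix a $k$-profile $g$, a side $i$ and a finite set $W$. As a function of $\xi^i$, choose a maximal set of bad points at mutual distances greater than $60L$. Split it into components by joining points at distance at most $1000L$. By \eqref{e:good}, a given point lies in a component of size at least $s$ with probability at most $(2^m\eps)^s$. So almost surely all components are skeletons. They are active, because a bad point within $170L$ of a component $S$ is within $60L$ of a chosen point, and that point must belong to $S$.

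Let $\cs$ be the family of components within distance $200L$ of $W$. Let $Z$ be the set of $z\in\Lambda_k$ whose cells meet $W$ and which are at distance greater than $60L$ from every $S\in\cs$. By maximality all points of $Z$ are good. Put
\[
\cf=\bigcap_{S\in\cs}\cf(S),\qquad\Pi=\prod_{S\in\cs}w(S)\ge1 .
\]

\begin{lemma}\label{l:cross}
In this set-up the following hold.
\begin{enumerate}
\item[\rm i.] $\P_i(\cf)=1/\Pi$ and $\E\,\Pi^{m_k}\le\exp(401^d\eps\,\#W)$.
\item[\rm ii.] Condition on $\xi^i$, and on values of $\xi^j$ on the cores of $\cs$ for which $\cf$ holds. Then for each $z\in Z$, the event $\cc_k(g,z)$ fails with probability at most $\eps$.
\item[\rm iii.] On $\cf\cap\bigcap_{z\in Z}\cc_k(g,z)$, some surface $h$ with $|h-g|\le7H$ is open on $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
The cores are disjoint by \eqref{e:pi}, so $\P_i(\cf)=1/\Pi$. Bound $\Pi^{m_k}$ by the sum of $\prod w(S)^{m_k}$ over all finite families of skeletons that are within $200L$ of $W$ and at mutual distances greater than $1000L$. The factors are independent by Observation~\ref{o:local}. So the expectation is at most $\exp(\sum_S\E\,w(S)^{m_k})$, where $S$ runs over the skeletons within $200L$ of $W$, and \eqref{e:tail} gives (i).

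The event $\cc_k(g,z)$ depends on the core of $S$ only if $\dist(z,S)\le168L$. This holds for at most one $S\in\cs$. If it does, $z$ is in the rim of $S$, and (ii) is part of the definition of $\cf(S)$. If not, (ii) holds because $z$ is good. Part (iii) is Lemma~\ref{l:glue}, applied to the sets $B(S,61L)$.
\end{proof}

\begin{proposition}\label{p:plate}
The estimate \eqref{e:plate} holds at level $k+1$.
\end{proposition}

\begin{proof}
A $(k+1)$-profile is also a $k$-profile. If $\#W\le L^{16d}$, then Lemma~\ref{l:cross} gives
\[
\P_i(\cp_{k+1}(g,W))\ge\frac{1-\eps\,\#W}{\Pi}\ge\frac1{2\Pi},
\]
and $\E(2\Pi)^m\le2^{m+1}\le L'$.
\end{proof}

\subsection{Separating the Trials}
Let $g$ be a $k$-profile, $i$ a side and $P\subset\R^d$ a finite set. The region of $\xi^j$ that trial $t$ offers as a partner for $P$ is
\[
R_j(t,P)=B\Bigl(\pi_j^{g+t}\bigl(\{v:\dist(\pi_i^{g+t}(v),P)\le100L\}\bigr),\ 200L\Bigr).
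\]

\begin{lemma}\label{l:trials}
The trials have the following properties.
\begin{enumerate}
\item[\rm i.] If $t_1,t_2\in\ct$ and $|\pi_i^{g+t_1}(v_1)-\pi_i^{g+t_2}(v_2)|\le2000L$ for both sides $i$ and some $v_1,v_2\in\Z^d$, then $t_1=t_2$.
\item[\rm ii.] For each $t\in\ct$, the set $R_j(t,P)$ meets $R_j(t',P)$ for at most $(\#P)^2$ trials $t'$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i) we have $|v_1-v_2|\le2000L$, so $|t_1-t_2|\le7000L<L^2$ by \eqref{e:pi}. For (ii), fix $p,p'\in P$, and suppose that $R_j(t,\{p\})$ meets $R_j(t_l,\{p'\})$ for $l=1,2$. Then there are sites $v_l$ such that $\pi_i^{g+t_l}(v_l)$ is within $100L$ of $p'$ and $\pi_j^{g+t_l}(v_l)$ is within $200L$ of $R_j(t,\{p\})$. The last set has diameter at most $900L$ by \eqref{e:pi}. So $t_1=t_2$ by (i).
\end{proof}

\subsection{Most Cells are Good}
\begin{proposition}\label{p:cup}
For every $(k+1)$-profile $g$ and $z'\in\Lambda_{k+1}$ we have $\P(\cc_{k+1}(g,z')^c)\le2\eps'^5$.
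\end{proposition}

\begin{proof}
Let $W=B(z',3L')$. For $t\in\ct$ consider the $k$-profile
\[
g_t(v)=g(v)+3H'(|v-z'|/L'-2)+t .
\]
If for some $t$ a surface within $7H$ of $g_t$ is open on $W$, then that surface shows that $\cc_{k+1}(g,z')$ holds.

Consider the pairs $(t,z)$ where $t\in\ct$ and the cell of $z\in\Lambda_k$ meets $W$. There are at most $L^{9d}$ of them. A pair \emph{fails} if $\cc_k(g_t,z)$ fails. Two pairs are \emph{apart} if their points $\pi_i^{g_t}(z)$ are at distance greater than $16L$ for both sides $i$. Pairs that are mutually apart fail independently. By \eqref{e:cup}, the probability that $80$ such pairs fail is at most $(2\eps L^{9d})^{80}\le\eps^{40}$.

If this does not happen, take a maximal family of mutually apart failing pairs, and let $P_i$ be the set of its points $\pi_i^{g_t}(z)$. Then $\#P_i<80$, and there are at most $L^{800d}$ possibilities for $(P_1,P_2)$. By maximality, the cell of every failing pair $(t,z)$ lies in $W_1(t)\cup W_2(t)$, where
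\[
W_i(t)=\{v\in\Z^d:\dist(\pi_i^{g_t}(v),P_i)\le20L\},\qquad\#W_i(t)\le L^{2d}.
\]
Say that $t$ \emph{succeeds} if $W_1(t)$ and $W_2(t)$ are at distance at least $L$ and both events $\cp_k(g_t,W_i(t))$ hold. By Lemma~\ref{l:glue}, one successful trial gives the cup. We now fix deterministic $(P_1,P_2)$ and bound the probability that no trial succeeds.

The event $\cp_k(g_t,W_i(t))$ depends only on $\xi^i$ in $B(P_i,21L)$, and on $\xi^j$ in the set $R_j'(t)=B(\pi_j^{g_t}(W_i(t)),L)$. Discard each trial $t$ for which some $v$ has $\dist(\pi_i^{g_t}(v),P_i)\le30L$ for both $i$. By Lemma~\ref{l:trials}(i) this removes at most $80^2$ trials. For the others, $W_1(t)$ and $W_2(t)$ are at distance at least $L$, and $R_j'(t)$ is disjoint from $B(P_j,21L)$. By Lemma~\ref{l:trials}(ii) we can greedily select $L^{3/4}$ or more of them so that, for each $j$, the sets $R_j'(t)$ are pairwise disjoint.

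Condition on $\xi^1$ in $B(P_1,21L)$ and on $\xi^2$ in $B(P_2,21L)$. The plate events of the selected trials are then independent, with probabilities $\P_i(\cp_k(g_t,W_i(t)))$. By \eqref{e:plate}, all these probabilities are at least $L^{-1/4}$ outside an event of probability $2L^{2-m/4}$. Summing over $(P_1,P_2)$,
\[
\P(\cc_{k+1}(g,z')^c)\le\eps^{40}+L^{800d}\bigl(2L^{2-m/4}+e^{-L^{1/4}}\bigr)\le2\eps^{40}=2\eps'^5 .\qedhere
\]
\end{proof}

\begin{proposition}\label{p:good}
A point of $\Lambda_{k+1}$ is bad with probability at most $4\eps'^2$. In particular \eqref{e:good} holds at level $k+1$.
\end{proposition}

\begin{proof}
By Proposition~\ref{p:cup}, (B1) has probability at most $2\eps'^2$. By \eqref{e:good} and Observation~\ref{o:local}, (B2) holds for some trial with probability at most $L(L^{8d}\eps)^{40}\le\eps'^2$. By \eqref{e:tail}, (B3) holds for some trial with probability at most $L^{1+8d-m}\le\eps'^2$.
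\end{proof}

\section{Tail Estimates}\label{s:tail}
It remains to prove \eqref{e:tail} at level $k+1$. Fix a $(k+1)$-profile $g$, a side $i$, and a level $k+1$ skeleton $S'$ of size $s$. Let $W=B(S',61L')$, so that $\#W\le s(123L')^d$. For $t\in\ct$, let $\cs_t,Z_t,\cf_t,\Pi_t$ be the objects of Lemma~\ref{l:cross} for the $k$-profile $g+t$ and the set $W$. Then
\begin{equation}\label{e:Pi}
\E\,\Pi_t^{m_k}\le2^s .
\end{equation}
By Lemma~\ref{l:cross}(iii), the event $\cf(S')$ contains each of the events
\[
\cg_t=\cf_t\cap\bigcap_{z\in Z_t}\cc_k(g+t,z)\cap\bigcap_{z'\text{ in the rim of }S'}\ca(S',z')^c .
\]

\begin{lemma}\label{l:one}
If $S'$ is active, then $\P_i(\cg_t)\ge2^{-s}/\Pi_t$ for every $t\in\ct$.
\end{lemma}

\begin{proof}
Fix $\xi^i$. Call $S\in\cs_t$ \emph{small} if $\#S<40$. Let $z'$ be in the rim of $S'$, so that $z'$ is good. The event $\ca(S',z')$ depends on $\xi^j$ only in $B(\pi_j^g(z'),8L')$. It has $\P_i$-probability at most $\eps'^2$, by Markov's inequality and the failure of (B1). If the core of $S\in\cs_t$ meets this ball, then $S$ has a point in $B(z',9L')$. Since (B2) fails, there are fewer than $40$ such skeletons, and each is small and lies in $B(z',10L')$. Since (B3) fails, each has weight at most $L$.

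Fix $\xi^j$ on the cores of the skeletons of $\cs_t$ that are not small, at any values for which their events $\cf(S)$ hold. For the small skeletons, condition only on the events $\cf(S)$. In the resulting measure, the configurations on the small cores and the values at the sites outside all cores are independent variables. Each $\ca(S',z')$ now has probability at most $L^{40}\eps'^2\le\eps$. By Lemma~\ref{l:cross}(ii), each $\cc_k(g+t,z)$ with $z\in Z_t$ fails with probability at most $\eps$.

There are at most $sL^{9d}$ of these events. The one indexed by $z$ depends only on variables located within $9L'$ of $\pi_j^g(z)$, and likewise for $z'$. So each shares variables with at most $2(37L')^d\le L^{9d}$ others. Apply \eqref{e:lll} and average over the fixed values to get $\P_i(\cg_t\mid\cf_t)\ge2^{-s}$.
\end{proof}

Thus $w(S')\le2^s\Pi_t$. Since $1-m_{k+1}/m_k\ge2^{-k-2}$, H\"older's inequality and \eqref{e:Pi} give, for any event $\ce$,
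\begin{equation}\label{e:holder}
\E\bigl[w(S')^{m_{k+1}};\ce\bigr]\le2^{3ms}\,\P(\ce)^{2^{-k-2}} .
\end{equation}

\subsection{Case 1: Large Skeletons}
Suppose $s\ge2^{k+4}$. By Proposition~\ref{p:good}, $S'$ is active with probability at most $\eps'^s$. By \eqref{e:holder}, these skeletons contribute to the sum in \eqref{e:tail} at most
\begin{equation}\label{e:large}
\sum_{s\ge2^{k+4}}\bigl(2^{4m}(\eps')^{2^{-k-2}}\bigr)^s\le\sum_{s\ge2^{k+4}}(\eps')^{s2^{-k-3}}\le2\eps'^2 .
\end{equation}

\subsection{Case 2: Skeletons of Small Size}
For $s<2^{k+4}$ one trial is not enough, and we use all of them.

\begin{lemma}\label{l:small}
If $s<2^{k+4}$, then $\E\,w(S')^{m_{k+1}}\le6\cdot2^{7ms}\eps'^2$.
\end{lemma}

\begin{proof}
Let $n=2^{k+7}$, so that $n^2\le L^{1/2}$. Consider the points $\pi_i^{g+t}(z)$ where $t\in\ct$ and $z\in\Lambda_k\cap B(W,L')$ is bad for $g+t$. Let $\ce$ be the event that $n$ of these points are at mutual distances greater than $60L$. There are at most $L^{11d}$ candidate pairs $(t,z)$. So Observation~\ref{o:local} and \eqref{e:good} give $\P(\ce)\le(L^{11d}\eps)^n\le\eps^{n/2}$. By \eqref{e:holder}, the event $\ce$ contributes at most $2^{3ms}\eps'^2$ to the expectation.

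Now fix $\xi^i$ such that $S'$ is active and $\ce$ fails. All the points above are within $60L$ of a set $P$ with fewer than $n$ elements. Every skeleton of every $\cs_t$ has fewer than $n$ points and lies in $B(W,L')$, since otherwise a connected part of it with $n$ points would cause $\ce$. So the cores of $\cs_t$ lie in $R_j(t,P)$. By Lemma~\ref{l:trials}(ii), for each $t$ the events $\cf_t$ and $\cf_{t'}$ are independent under $\P_i$ for all but at most $n^2$ trials $t'$.

Let $U=\sum_t\Pi_t\mathbf 1_{\cg_t}$ and $\Pi^*=\max_t\Pi_t$. By Lemma~\ref{l:one}, and because $\cg_t\subset\cf_t$,
\[
\E[U\mid\xi^i]\ge2^{-s}L,\qquad\E[U^2\mid\xi^i]\le L^2+n^2L\,\Pi^* .
\]
The event $\{U>0\}$ implies $\cf(S')$, so Cauchy--Schwarz gives $w(S')\le4^s(1+L^{-1/2}\Pi^*)$. By Proposition~\ref{p:good} and \eqref{e:Pi},
\[
\E\bigl[w(S')^{m_{k+1}};\ce^c\bigr]\le(2\cdot4^s)^{2m}\bigl(\P(S'\text{ is active})+L^{1-m/2}2^s\bigr)\le5\cdot2^{7ms}\eps'^2 .\qedhere
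\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:rec}]
By \eqref{e:large} and Lemma~\ref{l:small}, the sum in \eqref{e:tail} at level $k+1$ is at most
\[
2\eps'^2+6\eps'^2\sum_{s<2^{k+4}}2^{8ms}\le L\eps'^2\le\eps',
\]
because $L=2^{C_0d8^k}$. The other two estimates are Propositions~\ref{p:plate} and~\ref{p:good}.
\end{proof}

\section{Obstructions to Embedding}\label{s:no}

\subsection{The Lower Bound in Theorem~\ref{t:main}}
This is a standard first moment bound. If $M<\rho_d(q)$, then given $\phi(0)$ there are at most $(q-1)^n$ possibilities for $\phi(e_1),\dots,\phi(ne_1)$. These sites are distinct, so their colours are right with probability $q^{-n}$. Let $n\to\infty$ and take a union over $\phi(0)$. This completes the proof of Theorem~\ref{t:main}.

\subsection{There is no Bi-Lipschitz Bijection}
We find a family of patterns that is exponentially larger than the set of possible images of any one member. The member that occurs first in $\X$ then has no image in $\Y$ at a comparable distance.

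\begin{proof}[Proof of Theorem~\ref{t:no}(i)]
Fix an integer $M$. We rule out bijections $\phi$ such that $\phi$ and $\phi^{-1}$ are $M$-Lipschitz in the maximum norm. Choose distinct colours, named $0$ and $1$, with $\mu(0),\mu(1)>0$ and $\mu(0)\ge\nu(0)$. Fix an integer $r>(60M^2)^d\mu(1)^{-2}$ and put $s=2^{r+1}$. Let $n\to\infty$ through multiples of $r$, and divide the cube $Q=\{0,\dots,ns-1\}^d$ into $k=n^d$ subcubes of side $s$.

Consider the following patterns on $Q$. Each subcube has exactly two sites of colour $1$, at $p$ and $p+z$, and its other sites have colour $0$. Relative to the corner of the subcube, $p\in[0,2^r)^d$. The displacement $z$ lies in $[2^{t-1},2^t)^d$ for a \emph{type} $t\in\{1,\dots,r\}$, and each type occurs in $k/r$ subcubes. Put $\Gamma=s^{dk}\prod_{t=1}^r2^{dtk/r}$. There are $r^ke^{-o(k)}$ ways to assign the types, so $\X$ shows one of these patterns on $Q$ with probability
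\[
\alpha=e^{-o(k)}\,r^k4^{-dk}\,\Gamma\,\mu(0)^{\#Q-2k}\mu(1)^{2k}.
\]
Take $\lceil n/\alpha\rceil$ disjoint translates of $Q$ inside $B(0,R)$, where $R\ge n$ and $R^d\le e^{o(k)}/\alpha$. With probability at least $1-e^{-n}$ one of them, say $Q'$, shows such a pattern. Condition on $\X$.

For a bijection $\phi$ as above with $|\phi(0)|\le n$, record the set $\phi(Q')$ and the images of the $2k$ sites of colour $1$. We count the possible records. The image of a corner of $Q'$ has at most $e^{o(k)}/\alpha$ possible positions; fix one. The finite set $\phi(Q')$ is determined by the lattice edges that leave it. If such an edge starts at $\phi(v)$, then $v$ is within distance $M$ of the complement of $Q'$, because $\phi$ is onto and $\phi^{-1}$ is $M$-Lipschitz. With constants depending on $d$, $M$ and $s$, there are $O(n^{d-1})$ such sites $v$, and each has $O(n^d)$ possible images. Hence there are $e^{o(k)}$ possibilities for $\phi(Q')$.

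List the subcubes so that consecutive ones are adjacent, starting at the chosen corner. Each site $p$ then has at most $(5Ms)^d$ possible images, given the previous one. Its partner of type $t$ has at most $(3M2^t)^d$. So there are at most $e^{o(k)}\alpha^{-1}(15M^2)^{dk}\Gamma$ records. The field $\Y$ agrees with a given record with probability at most $\nu(0)^{\#Q-2k}\le\mu(0)^{\#Q-2k}$. The probability that some such $\phi$ is an embedding is therefore at most
\[
e^{-n}+e^{o(k)}\Bigl(\frac{(60M^2)^d}{r\mu(1)^2}\Bigr)^k ,
\]
which tends to $0$. A union over $M$ finishes the proof.
\end{proof}

\subsection{Infinitely Many Colours}
Each rare colour forces an embedding to bend at its own scale. But a Lipschitz map can bend at most locations on only boundedly many scales. This is the well-known principle of quantitative differentiation (see \cite{Dor}), and we need only its martingale form on a line.

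\begin{proof}[Proof of Theorem~\ref{t:no}(ii)]
Fix an integer $M$, and consider embeddings that are $M$-Lipschitz in the maximum norm. For a colour $a$ with small $\mu(a)>0$, let $r=r(a)$ be the largest power of $2$ with $(9Mr)^d\mu(a)\le\frac12$. Each cube $Q_l=lre_1+\{0,\dots,r-1\}^d$, $l\ge0$, contains the colour $a$ in $\X$ with probability at least some $c=c(d,M)>0$. Group these cubes into consecutive \emph{segments} of $b$ cubes, where $b$ is a large power of $2$ depending only on $d$ and $M$.

Call a segment \emph{rich} if at least $cb/2$ of its cubes contain $a$. For large $b$ this has probability at least $0.9$. So almost surely, for all large $n$, at least $0.8n$ of the first $n$ segments are rich. Call a segment \emph{straight} for $\phi$ if, for each of its cubes $Q_l$, the point $\phi(lre_1)$ is within $r$ of the linear interpolation of $\phi$ between consecutive multiples of $bre_1$.

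Condition on $\X$ and let $n$ be large. Suppose that $\phi$ is an embedding with $|\phi(0)|\le n$ for which at least half of the first $n$ segments are straight. Record the set of rich straight segments among them, which has at least $0.3n$ elements. Record also the points $\phi(lbre_1)$, $0\le l\le n$, rounded to $r\Z^d$. There are at most $2^n(2n+3)^d(2Mb+5)^{dn}$ records. Each record specifies at least $0.15cbn$ sites of colour $a$ in $\X$, and for each of them a ball of radius $3Mr$ that contains its image. The images are distinct, and each ball has at most $(9Mr)^d$ sites. So $\Y$ admits such images with probability at most $2^{-0.15cbn}$.

For large $b$ the resulting bound is summable in $n$. Hence almost surely, for every such colour $a$ and every embedding $\phi$, at least half of the first $n$ segments are not straight when $n$ is large.

Suppose an embedding $\phi$ exists. For powers of two $t\le T$, let $V_T(t)$ be the average of
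\[
t^{-2}\|\phi((l+1)te_1)-\phi(lte_1)\|^2\qquad\text{over }0\le l<T/t .
\]
This lies in $[0,dM^2]$ and is non-increasing in $t$. The difference $V_T(r)-V_T(br)$ is the average, over segments, of the variance of the $b$ slopes $(\phi((l+1)re_1)-\phi(lre_1))/r$ in the segment. In a segment that is not straight, some slope differs from their mean by at least $1/b$, so the variance is at least $b^{-3}$. Thus $V_T(r)-V_T(br)\ge\frac12b^{-3}$ for large $T$. As $\mu$ has infinite support, we can choose more than $2dM^2b^3$ colours whose intervals $[r(a),br(a)]$ are disjoint. For large $T$ their decrements add up to more than $dM^2$, a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} N.~Alon and J.~H. Spencer. \emph{The Probabilistic Method}. Fourth edition, Wiley, 2016.

\bibitem{BSS} R.~Basu, V.~Sidoravicius and A.~Sly. Lipschitz embeddings of random fields. \emph{Probab. Theory Related Fields} 172 (2018), 1121--1179. arXiv:1609.01273.

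\bibitem{BS} R.~Basu and A.~Sly. Lipschitz embeddings of random sequences. \emph{Probab. Theory Related Fields} 159 (2014), 721--775.

\bibitem{BBTZ} I.~Benjamini, M.~Braverman, E.~Tzalik and G.~Zakharov. Matching random point sets with minimum distortion. arXiv:2611.06845.

\bibitem{BeSh} I.~Benjamini and A.~Shamov. Bi-Lipschitz bijections of $\Z$. \emph{Anal. Geom. Metr. Spaces} 3 (2015).

\bibitem{BK} D.~Burago and B.~Kleiner. Separated nets in Euclidean space and Jacobians of biLipschitz maps. \emph{Geom. Funct. Anal.} 8 (1998), 273--282.

\bibitem{DDGHS} N.~Dirr, P.~W. Dondl, G.~R. Grimmett, A.~E. Holroyd and M.~Scheutzow. Lipschitz percolation. \emph{Electron. Commun. Probab.} 15 (2010), 14--21.

\bibitem{Dor} J.~R. Dorronsoro. A characterization of potential spaces. \emph{Proc. Amer. Math. Soc.} 95 (1985), 21--31.

\bibitem{DKK} M.~Dymond, V.~Kalu\v{z}a and E.~Kopeck\'a. Mapping $n$ grid points onto a square forces an arbitrarily large Lipschitz constant. \emph{Geom. Funct. Anal.} 28 (2018), 589--644.

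\bibitem{Gacs} P.~G\'acs. Clairvoyant embedding in one dimension. \emph{Random Structures Algorithms} 47 (2015), 520--560.

\bibitem{GH} G.~R. Grimmett and A.~E. Holroyd. Lattice embeddings in percolation. \emph{Ann. Probab.} 40 (2012), 146--161.

\bibitem{GLR} G.~R. Grimmett, T.~M. Liggett and T.~Richthammer. Percolation of arbitrary words in one dimension. \emph{Random Structures Algorithms} 37 (2010), 85--99.

\bibitem{LYZ} Z.~Li, R.~Yu and T.~Zheng. Quasi-isometric rigidity for random subsets in products of trees. arXiv:2606.05089.

\bibitem{McM} C.~T. McMullen. Lipschitz maps and nets in Euclidean space. \emph{Geom. Funct. Anal.} 8 (1998), 304--314.

\end{thebibliography}

\end{document}
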